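\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem*{defintro}{Definition}
\theoremstyle{remark}
\newtheorem*{rkintro}{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\ls}{\preccurlyeq_\sigma}
\newcommand{\es}{\approx_\sigma}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\hA}{\widehat{A}}

\title{Measure equivalence superrigidity of generic Artin groups\\ of arbitrary dimension}
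\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every Artin group is superrigid for measure equivalence. Fix $m\ge 3$, and draw the labels of an Artin group $A$ on $n$ generators uniformly from $\{2,3,\dots,m,\infty\}$. With probability tending to $1$, every countable group that is measure equivalent to $A$ is commensurable to $A$ up to a finite kernel.

This follows from an explicit criterion on the defining graph, which restricts neither the dimension nor the parabolic subgroups. In particular, every Artin group is a parabolic subgroup of a superrigid one, and there are superrigid Artin groups of type FC of arbitrarily large dimension.

We also classify these groups up to measure equivalence, determine their commensurators and lattice envelopes, and show that each of their free ergodic probability measure-preserving actions is determined, up to virtual conjugacy, by its von Neumann algebra.
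\end{abstract}

\section{Introduction}

This paper establishes measure equivalence superrigidity for a class of Artin groups that contains almost all of them, and whose parabolic subgroups run through all Artin groups. Rigidity of orbit equivalence relations, of crossed product von Neumann algebras and of lattice embeddings follows.

\subsection{Artin groups}

Let $\Gamma$ be a finite simple graph with vertex set $S$, in which each edge $st$ carries an integer label $m_{st}\ge 2$. We put $m_{st}=\infty$ for distinct nonadjacent vertices. The \emph{Artin group} of $\Gamma$ is
\[
A_\Gamma=\big\langle\, S \ \big|\ \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ for } m_{st}<\infty\,\big\rangle .
\]
The label-preserving automorphisms of $\Gamma$ act on $A_\Gamma$, and so does the involution that inverts every generator. We write $\hA_\Gamma=A_\Gamma\rtimes(\Aut(\Gamma)\times\ZZ/2\ZZ)$. Our results involve two conditions on $\Gamma$.

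\begin{defintro}
The graph $\Gamma$ has the \emph{extension property} if for every $X\subseteq S$ with $|X|\le 8$ and every map $\ell:X\to\{2,\infty\}$, some $s\in S\setminus X$ satisfies $m_{sx}=\ell(x)$ for all $x\in X$. It is \emph{braid-connected} if any two vertices are joined by a path of edges with labels at least $3$.
\end{defintro}

\subsection{Measure equivalence rigidity}

A \emph{coupling} of two countable groups is a nonzero standard $\sigma$-finite measure space on which they act by commuting measure-preserving actions, each of them free and with a fundamental domain of finite measure. Following Gromov, two groups are \emph{measure equivalent} if they have a coupling. A group $G$ is \emph{superrigid} if every countable group measure equivalent to $G$ is commensurable to $G$ up to finite kernels.

After Furman's work on higher rank lattices \cite{Fur1}, superrigidity was proved by Kida for mapping class groups \cite{Kid} and by Guirardel and Horbez for $\Out(F_N)$ \cite{GH}. Horbez and Huang \cite{HH1} proved it for a family of $2$-dimensional Artin groups of hyperbolic type, which Huang, Osajda and Vaskou later enlarged \cite{HOV}. These proofs rest on a $\mathrm{CAT}(-1)$ metric on the Deligne complex. The higher-dimensional case, and type FC in particular, is raised in \cite[Remark~6.4]{HH1}. To our knowledge, the only superrigid Artin groups known in dimension greater than $2$ are those commensurable to mapping class groups, such as the affine types $\widetilde A_n$ and $\widetilde C_n$ \cite{CC}. Right-angled Artin groups with finite outer automorphism group are classified up to measure equivalence, but they are not superrigid \cite{HH2}.

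\begin{theointro}\label{theo:rigid}
Let $\Gamma$ be braid-connected and have the extension property. Every countable group that is measure equivalent to $A_\Gamma$ admits a homomorphism to $\hA_\Gamma$ with finite kernel and finite-index image. In particular $A_\Gamma$ is superrigid.
\end{theointro}

\begin{corintro}\label{cor:generic}
\leavevmode
\begin{enumerate}
\item Choose the labels of a graph on $n$ vertices independently, with a common law giving probability at least $n^{-1/9}$ to each of the events $m_{st}=2$, $\ 3\le m_{st}<\infty$ and $m_{st}=\infty$. The resulting Artin group is superrigid with probability tending to $1$ as $n\to\infty$.
\item Every Artin group is a standard parabolic subgroup of a superrigid Artin group.
\item There are superrigid Artin groups of type FC of arbitrarily large dimension.
\end{enumerate}
\end{corintro}

The first assertion covers the uniform law on $\{2,\dots,m,\infty\}$, which is the model of \cite{GV}, for $3\le m\le n^{1/9}$. For fixed $m$, the random group contains any given Artin group with these labels as a parabolic subgroup, with probability tending to $1$. Its dimension thus tends to infinity, and it is neither of type FC nor of hyperbolic type.

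\paragraph*{The general statement.} Theorem~\ref{theo:rigid} is derived from a description of couplings, which also yields a classification. An isomorphism $A_{\Gamma_1}\to A_{\Gamma_2}$ is \emph{standard} if it is given on generators by $s\mapsto g\pi(s)^\varepsilon g^{-1}$, for some $g\in A_{\Gamma_2}$, some sign $\varepsilon$ and some isomorphism of labeled graphs $\pi$.

\begin{theointro}\label{theo:coupling}
Let $\Gamma_1$ and $\Gamma_2$ have the extension property. Then $A_{\Gamma_1}$ and $A_{\Gamma_2}$ are measure equivalent if and only if $\Gamma_1$ and $\Gamma_2$ are isomorphic as labeled graphs.

If the graphs are also braid-connected, then every coupling $\Sigma$ admits a measurable map $\sigma\mapsto\alpha_\sigma$ to the set of standard isomorphisms $A_{\Gamma_1}\to A_{\Gamma_2}$ such that, almost everywhere,
\[
\alpha_{(g_1,g_2)\sigma}=\ad(g_2)\circ\alpha_\sigma\circ\ad(g_1)^{-1}.
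\]
\end{theointro}

\begin{rkintro}
Braid-connectedness cannot simply be dropped from Theorem~\ref{theo:rigid}, as the right-angled case shows. Our method needs both labels $2$ and $\infty$. It does not treat complete defining graphs, nor higher-dimensional Artin groups of hyperbolic type.
\end{rkintro}

\paragraph*{Proof ingredients.} We follow the scheme of \cite{Fur1,Kid,HH1}: a coupling induces isomorphisms of a combinatorial object, and that object is rigid. Here the object is the poset of parabolic subgroups of small rank.

We use one recent result in an essential way: intersections of parabolic subgroups are parabolic, in every Artin group. This is proved in a 2026 preprint of OpenAI \cite{OAI}. For the examples we give in Corollary~\ref{cor:generic}(3), it was proved earlier by Antol\'in and Foniqi \cite{AF}. It allows us to assign to each subgroup on one side of a coupling a \emph{parabolic support} on the other side, as was done for graph products in \cite{HH2,EH}. The only negatively curved spaces that we use are Bass--Serre trees. On them we run the arguments of Adams \cite{Ada} and Monod--Shalom \cite{MS} for commuting subgroups.

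The main difficulty is that these trees do not see the parabolic subgroups defined by complete subgraphs. Such subgroups are arbitrary, and a coupling might a priori hide a large product inside one of them. For this reason we do not start from centralizers of generators, as is done in \cite{HH1}. We start from a free subgroup $H=\gen{s,t}$ with $m_{st}=\infty$, and consider its support $Q$. The normalizer of any parabolic subgroup $Q$ is virtually the product of $Q$ and its centralizer $C(Q)$.
\begin{itemize}
\item If $C(Q)$ is infinite, we send the product $Q\cdot C(Q)$ back through the coupling. On that side trees are available, and they force $Q$ to correspond exactly to $H$.
\item If $C(Q)$ is finite, the same support propagates to all the subgroups $H$. It becomes invariant under the whole group, which leads to a contradiction.
\end{itemize}
No information on the internal structure of $Q$ is needed. In the combinatorial step we reconstruct the elements of the group from the poset, in the spirit of \cite{Hua}, and conclude with a theorem of Crisp on dihedral Artin groups \cite{Cri}.

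\subsection{Orbit equivalence rigidity, $W^*$-rigidity, lattice embeddings}

We use the terminology of \cite[Section~10.2]{HH1} for actions.

\begin{theointro}\label{theo:applications}
Let $\Gamma$ be braid-connected and have the extension property, and let $A=A_\Gamma$.
\begin{enumerate}
\item Let $A\curvearrowright\Omega$ and $G\curvearrowright\Omega'$ be free ergodic measure-preserving actions on standard probability spaces, with $G$ any countable group. If they are stably orbit equivalent, or if $L^\infty(\Omega)\rtimes A\cong L^\infty(\Omega')\rtimes G$, then they are virtually conjugate.
\item If $A$ is a lattice in a locally compact second countable group $\mathsf G$, then the inclusion $A\to\hA_\Gamma$ extends to a continuous homomorphism $\mathsf G\to\hA_\Gamma$ with compact kernel.
\item Every isomorphism between finite-index subgroups of $A$ is the restriction of a unique standard automorphism. In particular $\Out(A)\cong\Aut(\Gamma)\times\ZZ/2\ZZ$.
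\end{enumerate}
\end{theointro}

\subsection{Organization of the paper}

Section~\ref{sec:background} collects facts about parabolic subgroups. Section~\ref{sec:supports} defines parabolic supports in a coupling and contains the arguments on trees. In Section~\ref{sec:recognition} we show that a coupling matches the parabolic subgroups of small rank. Section~\ref{sec:combinatorial} proves that the poset of these subgroups is rigid. The results stated above are deduced in Section~\ref{sec:theorems}.

\section{Background on parabolic subgroups}\label{sec:background}

\emph{We state the results on general Artin groups that we quote, and derive what we need about normalizers, trees and the extension property.}

\subsection{Parabolic subgroups}

Let $A=A_\Gamma$, and let $W$ be the Coxeter group obtained by adding the relations $s^2=1$. The kernel of $A\to W$ consists of the \emph{pure} elements. For $X\subseteq S$, let $A_X$ and $W_X$ be the subgroups generated by $X$. A conjugate of $A_X$ is a \emph{parabolic subgroup} of \emph{rank} $|X|$, and a coset $gA_X$ is a \emph{standard coset}. The rank depends only on the image $W'$ of the subgroup in $W$, and is monotone in $W'$: it is the dimension of the span of the vectors $wv-v$, with $w\in W'$, in the geometric representation.

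We write $N(\cdot)$ and $C(\cdot)$ for normalizers and centralizers, and
\[
X^\perp=\{s\in S\setminus X\mid m_{sx}=2\text{ for all }x\in X\}.
\]
A nonempty set $X$ is \emph{irreducible} if it has no partition into nonempty subsets $X_1,X_2$ with $X_2\subseteq X_1^\perp$. A \emph{free pair} is a set $\{s,t\}$ with $m_{st}=\infty$. We call $X$, and every conjugate of $A_X$, \emph{wide} if $X$ is irreducible and contains a free pair.

\begin{theo}\label{theo:parabolic}
The following hold in every Artin group.
\begin{enumerate}
\item \textup{\cite{Lek}} $A_X$ is the Artin group of the subgraph induced on $X$, and $A_X\cap A_{X'}=A_{X\cap X'}$.
\item \textup{\cite[Theorem~1.1 and Corollary~1.2]{OAI}} Every intersection of parabolic subgroups is parabolic.
\item \textup{\cite[Theorem~1.1]{BP}} A parabolic subgroup contained in $A_X$ has the form $gA_{X'}g^{-1}$ with $g\in A_X$ and $X'\subseteq X$.
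\item \textup{\cite[Lemma~2.4]{BP}} A pure element that normalizes $A_X$ induces an inner automorphism of $A_X$.
\item \textup{\cite[Proposition~4.5 and Lemma~4.7]{GP}} Finitely many standard cosets that intersect pairwise have a common element.
\end{enumerate}
\end{theo}

By (1) and (3), if $P\subsetneq Q$ are parabolic, then $P$ has smaller rank than $Q$ and infinite index in $Q$. Chains of parabolic subgroups therefore have bounded length.

\begin{lemma}\label{lemma:core}
Let $X$ be irreducible, and let $L$ be a subgroup normalized by $A_X$. If $L\subseteq A_{S\setminus\{s\}}$ for some $s\in X$, then $L\subseteq A_{X^\perp}$.
\end{lemma}

\begin{proof}
Let $s\in S$ and $I=S\setminus\{s\}$. The subgroup $A_I\cap sA_Is^{-1}$ is parabolic and contains $A_{s^\perp}$. Its image in $W$ lies in $W_I\cap sW_Is$, which equals $W_{s^\perp}$ by \cite[Lemma~2.25]{AB}. Comparing ranks gives $A_I\cap sA_Is^{-1}=A_{s^\perp}$.

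Hence, if $s\in X$ and $L\subseteq A_{S\setminus\{s\}}$, then $L\subseteq A_{s^\perp}$. This gives $L\subseteq A_{S\setminus\{t\}}$ for every $t$ with $m_{st}\neq 2$. By irreducibility, $L\subseteq A_{t^\perp}$ for every $t\in X$.
\end{proof}

\subsection{Trees and normalizers}\label{sec:trees}

A free pair $Z=\{s,t\}$ gives a splitting $A=A_{S\setminus\{s\}}\ast_{A_{S\setminus Z}}A_{S\setminus\{t\}}$. Let $T_Z$ be its Bass--Serre tree, and $e_Z$ the base edge. Pointwise stabilizers of nonempty subtrees of $T_Z$ are proper parabolic subgroups.

The edge $e_Z$ is the bridge between the fixed subtrees of $s$ and $t$, so it lies on the axis of $st$. Its $A_Z$-translates form a copy of the Bass--Serre tree of $\gen s\ast\gen t$. Thus $A_Z$ contains two hyperbolic elements with no common fixed end, and preserves no nonzero finite measure on $\partial T_Z$.

\begin{lemma}\label{lemma:normalizer}
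\leavevmode
\begin{enumerate}
\item For every parabolic subgroup $P$, the group $P\cdot C(P)$ has finite index in $N(P)$.
\item Let $X$ be wide. Then $C(A_X)=A_{X^\perp}$. If $gA_{X'}g^{-1}=A_X$, then $X'=X$ and $g\in A_X\times A_{X^\perp}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $P=A_X$. Let $g\in N(A_X)$, with image $w\in W$. The shortest element of $W_Xw$ has a lift to $A$ that permutes $X$ by conjugation \cite[proof of Lemma~2.2]{BP}. Up to this lift and an element of $A_X$, the element $g$ is pure. By Theorem~\ref{theo:parabolic}(4), the image of $N(A_X)$ in $\Out(A_X)$ is therefore finite. The kernel of this map is $A_X\cdot C(A_X)$.

(2) Let $Z\subseteq X$ be a free pair. The group $C(A_X)$ preserves the fixed subtrees of both elements of $Z$, so it fixes $e_Z$ and lies in $A_{S\setminus Z}$. Lemma~\ref{lemma:core} gives $C(A_X)=A_{X^\perp}$.

Since $W_X$ is irreducible and infinite, Deodhar's description of conjugacy of parabolic subgroups (\cite{Deo}, see also \cite[Section~3.1]{Kra}) shows that $wW_{X'}w^{-1}=W_X$ forces $X'=X$ and $w\in W_X\times W_{X^\perp}$. So $g$ is pure up to an element of $A_X\times A_{X^\perp}$, and Theorem~\ref{theo:parabolic}(4) gives $g\in A_X\cdot C(A_X)$.
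\end{proof}

\subsection{The extension property}

\begin{lemma}\label{lemma:extension}
Assume that $\Gamma$ has the extension property.
\begin{enumerate}
\item Every vertex belongs to a free pair. Any two free pairs are contained in $Y^\perp$ for some free pair $Y$.
\item If $|X|\le 7$, then $X$ is the intersection of the sets $Y^\perp$ over all free pairs $Y\subseteq X^\perp$.
\item If $Y$ is a free pair, then $Y^\perp$ is wide and $Y^{\perp\perp}=Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|X|\le 7$ and $u\notin X$. Choose $v\in X^\perp$ with $m_{uv}=\infty$, and then $v'\in X^\perp$ with $m_{vv'}=\infty$. The free pair $Y=\{v,v'\}$ satisfies $X\subseteq Y^\perp$ and $u\notin Y^\perp$. This proves (1) and (2). If $Y$ is a free pair, any two vertices of $Y^\perp$ have label $\infty$ with a common third vertex of $Y^\perp$, so $Y^\perp$ is wide. Finally $Y^{\perp\perp}=Y$ by (2).
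\end{proof}

\section{Couplings, parabolic supports and trees}\label{sec:supports}

\emph{We compare subgroups on the two sides of a coupling, and analyze how a pair of commuting subgroups on one side is placed with respect to a tree on the other side. The Artin groups in this section are arbitrary.}

\medskip

Let $(\Sigma,\mu)$ be a coupling of $A_1=A_{\Gamma_1}$ and $A_2=A_{\Gamma_2}$. Each definition and statement below has a mirror version with the two sides exchanged, which we use freely. Statements about a point $\sigma\in\Sigma$ are meant for almost every $\sigma$. As only countably many subgroups are involved, we may discard one invariant null set for all of them. For $K\le A_2$ and a $K$-invariant set $E$, we write $\mu(E/K)$ for the measure of a fundamental domain.

\subsection{Comparing subgroups}

The following is an analogue for couplings of Popa's intertwining relation.

\begin{de}
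Let $H\le A_1$ and $K\le A_2$. An \emph{$(H,K)$-sheet} is a measurable $(H\times K)$-invariant subset of $\Sigma$ that meets the $A_2$-orbits in a bounded number of $K$-orbits. We write $H\ls K$ if $\sigma$ lies in the essential union of all $(H,K)$-sheets, and $H\es K$ if both $H\ls K$ and $K\ls H$.
\end{de}

An $(H,K)$-sheet $E$ satisfies $\mu(E/K)<\infty$. We always have $H\ls A_2$ and $\{1\}\ls\{1\}$. The relation is equivariant:
\begin{equation}\label{eq:equivariance}
H\ls K\iff g_1Hg_1^{-1}\preccurlyeq_{(g_1,g_2)\sigma}g_2Kg_2^{-1}.
\end{equation}
A \emph{field} is a measurable $A_2$-equivariant map defined on an $A_2$-invariant subset of $\Sigma$.

\begin{lemma}\label{lemma:calculus}
Let $H,H'\le A_1$ and $K,K'\le A_2$.
\begin{enumerate}
\item If $f$ is an $H$-invariant field of finite subsets of a countable $A_2$-set, then $H\ls\Stab(d)$ for every $d\in f(\sigma)$.
\item The relation $H\ls K$ persists if we shrink $H$, enlarge $K$, or replace $K$ by a finite-index subgroup. If $H\ls K$ and $H\ls K'$, then $H\ls K\cap K'$.
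\item If $H\ls K\ls H'$, then $H\cap H'$ has finite index in $H$. In particular, $H\ls\{1\}$ implies that $H$ is finite.
\item If $H\es K$, then $H$ and $K$ are measure equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sets $\{\sigma\mid d\in f(\sigma),\ |f(\sigma)|\le n\}$ are $(H,\Stab(d))$-sheets.

(2) Shrinking $H$ is clearly allowed. An $(H,K)$-sheet $E$ defines an $H$-invariant field $f_E(\sigma)=\{gK\mid g^{-1}\sigma\in E\}$ of finite subsets of $A_2/K$. Apply (1) to its image in $A_2/K'$ when $K\subseteq K'$, to its preimage in $A_2/K'$ when $K'$ has finite index in $K$, and to a product $f_E\times f_{E'}$ for the last assertion.

(3) Let $E$ be an $(H,K)$-sheet and $E'$ a $(K,H')$-sheet with $\mu(E\cap E')>0$. The sets $h(E\cap E')$, for $h\in H/(H\cap H')$, are $K$-invariant subsets of $E$. They all have the same positive measure modulo $K$, and they have bounded overlap because $E'$ is a sheet. As $\mu(E/K)<\infty$, the index is finite.

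(4) With $H'=H$, the set $E\cap E'$ above is a coupling of $H$ and $K$.
\end{proof}

By Lemma~\ref{lemma:calculus}(2) and Theorem~\ref{theo:parabolic}, there is a smallest parabolic subgroup $Q\le A_2$ such that $H\ls Q$. We call it the \emph{parabolic support} of $H$ at $\sigma$ and denote it by $\varphi_\sigma(H)$. The mirror notion is denoted by $\psi_\sigma(K)$. The support of an infinite group is nontrivial. By \eqref{eq:equivariance}, $\sigma\mapsto\varphi_\sigma(H)$ is an $N(H)$-invariant field, so
\begin{equation}\label{eq:normalizer}
N(H)\ls N(\varphi_\sigma(H)).
\end{equation}

\subsection{Commuting subgroups and trees}

Let $T=T_Z$ be the tree of a free pair of $\Gamma_2$, with vertex set $V$. A subgroup $H\le A_1$ is \emph{elliptic at $\sigma$} if $\varphi_\sigma(H)$ fixes a vertex of $T$. By Lemma~\ref{lemma:calculus}(1), this holds wherever some $H$-invariant field of finite subsets of $V$ is nonempty.

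The half-trees generate a compact metrizable topology on $\overline T=V\cup\partial T$. We will use the following observation.
\begin{itemize}
\item[$(\ast)$] To every probability measure $\nu$ on $\overline T$ that is not carried by one or two ends, one can associate a nonempty finite subset of $V$, in a Borel and equivariant way.
\end{itemize}
Indeed, if $\nu(V)>0$, take the vertices of maximal mass. Otherwise, restrict $\nu^{\otimes 3}$ to the triples of distinct ends, push it to $V$ by the median map, and do the same.

\begin{lemma}\label{lemma:commuting}
Let $H,H'\le A_1$ be commuting subgroups. On the set $\Sigma'$ of points at which neither of them is elliptic, there is an $HH'$-invariant field of sets of one or two ends of $T$.
\end{lemma}

\begin{proof}
The set $\Sigma'$ is invariant under $HH'\times A_2$. Let $B$ be the Poisson boundary of a symmetric generating random walk on $H$. The action of $H$ on $B$ is amenable \cite{Zim}, and every equivariant measurable map from $B$ to a separable unitary representation of $H$ is essentially constant \cite{Kai}. By a \emph{$B$-field} we mean a measurable map on $B\times\Sigma'$ that is $A_2$-equivariant and invariant under the diagonal action of $H$.

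Every $B$-field of finite subsets of $V$ is almost everywhere empty. Otherwise, its normalized indicator functions would give a nonzero equivariant map from $B$ to the Hilbert space of fields $\Sigma'\to\ell^2(V)$ that are square integrable on $\Sigma'/A_2$. This map is constant, and its value is a nonzero $H$-invariant field. Taking the vertices where this field has maximal nonzero modulus, we would find that $H$ is elliptic on a non-null subset of $\Sigma'$.

The action of $H$ on $B\times(\Sigma'/A_2)$ is amenable, so there is a $B$-field of probability measures on $\overline T$. By $(\ast)$ and the previous paragraph, every such $B$-field is almost everywhere carried by one or two ends. Hence there is a $B$-field of nonempty finite sets of ends, and every $B$-field of finite sets of ends has cardinality at most $2$. These $B$-fields are closed under finite unions, so there is a largest one, which we call $e$. For $h'\in H'$, the map $(b,\sigma)\mapsto e(b,h'\sigma)$ is again a $B$-field. By maximality, $e(b,h'\sigma)=e(b,\sigma)$.

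Let $\nu_\sigma$ be the average over $b\in B$ of the uniform measure on $e(b,\sigma)$. This is an $H'$-invariant field. Since $H'$ is not elliptic on $\Sigma'$, the measure $\nu_\sigma$ is carried by one or two ends, by $(\ast)$. Its set of atoms is also $H$-invariant, because $H$ preserves the measure class of $B$.
\end{proof}

For $\xi\in\partial T$, let $P_\xi$ be the group of elements of $A_2$ that fix some ray to $\xi$ pointwise. It is an increasing union of proper parabolic subgroups, hence is itself a proper parabolic subgroup.

\begin{lemma}\label{lemma:ends}
Let $H\le A_1$ be nonamenable, and let $e$ be an $H$-invariant field of finite sets of ends of $T$. For every $\xi\in e(\sigma)$, the group $P_\xi$ is nontrivial and $H\ls N(P_\xi)$.
\end{lemma}

\begin{proof}
The second assertion is Lemma~\ref{lemma:calculus}(1), applied to the field $\{P_\xi\mid\xi\in e(\sigma)\}$.

Let $\partial_0$ be the set of ends with $P_\xi=\{1\}$. For $v\in V$ and $\xi\in\partial_0$, the chain condition shows that the ray $[v,\xi)$ has a shortest initial segment with trivial pointwise stabilizer. The group $A_2$ acts freely on the set of such oriented segments, so we obtain an equivariant Borel map $j:V\times\partial_0\to A_2$. Let $v_0,v_1,\dots$ be the ray from a fixed base vertex to $\xi$, and put $\lambda_n(\xi)=\frac1n\sum_{i<n}\delta_{j(v_i,\xi)}$. Two rays to the same end eventually coincide, so
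\[
\|\lambda_n(g\xi)-g\lambda_n(\xi)\|_1\longrightarrow 0\qquad(g\in A_2,\ \xi\in\partial_0).
\]
Extend $\lambda_n$ to nonempty finite subsets of $\partial_0$ by averaging.

Suppose that the set where $e(\sigma)$ meets $\partial_0$ is not null, and let $D$ be a fundamental domain for $A_2$ in it. Define $u_n(g\sigma)=\lambda_n(e(\sigma)\cap\partial_0)(g^{-1})$ for $g\in A_2$ and $\sigma\in D$. Then $u_n\in L^1(\Sigma)$ has norm $\mu(D)$, and dominated convergence gives $\|u_n\circ h-u_n\|_1\to 0$ for every $h\in H$. Integrating $u_n$ over the translates of a fundamental domain for $H$ produces almost invariant vectors in $\ell^1(H)$. This contradicts nonamenability.
\end{proof}

\section{Recognizing parabolic subgroups}\label{sec:recognition}

\emph{We show that almost every point of a coupling determines a bijection between the parabolic subgroups of small rank on the two sides. From now on, $\Gamma_1$ and $\Gamma_2$ have the extension property, and their vertex sets are denoted by $S_1$ and $S_2$.}

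\subsection{Matching products}

\begin{lemma}\label{lemma:factor}
Let $X\subseteq S_1$ be wide, and let $M,M'\le A_2$ be commuting subgroups. If $A_X\ls MM'$, then $M\ls A_{X^\perp}$ or $M'\ls A_{X^\perp}$.
\end{lemma}

\begin{proof}
Let $Z\subseteq X$ be a free pair. We apply the mirror version of Lemma~\ref{lemma:commuting} to $M$, $M'$ and the $A_1$-tree $T_Z$. The set $\Sigma'$ where neither group is elliptic is invariant under $A_1\times MM'$. If $E$ is an $(A_X,MM')$-sheet, the field of ends descends to an $A_X$-equivariant map on the finite measure space $(E\cap\Sigma')/MM'$. Averaging gives an $A_X$-invariant finite measure on $\partial T_Z$, which must vanish by Section~\ref{sec:trees}. So $E\cap\Sigma'$ is null.

We may therefore assume that $P=\psi_\sigma(M)$ fixes a vertex of $T_Z$. By \eqref{eq:normalizer} we have $A_X\ls MM'\ls N(P)$. A finite-index subgroup of $A_X$ thus normalizes $P$, and preserves its fixed subtree. This subtree then contains the axis of every hyperbolic element of $A_X$, and in particular every edge $ge_Z$ with $g\in A_X$. Lemma~\ref{lemma:core} gives
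\[
P\subseteq\bigcap_{g\in A_X}gA_{S_1\setminus Z}\,g^{-1}\subseteq A_{X^\perp}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:matching}
Let $Y\subseteq S_1$ be a free pair, and let $M,M'\le A_2$ be infinite commuting subgroups. If $A_Y\times A_{Y^\perp}\ls MM'$, then, up to exchanging $M$ and $M'$, we have $A_Y\es M$ and $A_{Y^\perp}\es M'$.
\end{prop}

\begin{proof}
Write $H=A_Y$ and $H'=A_{Y^\perp}$. By Lemma~\ref{lemma:extension}(3), we can apply Lemma~\ref{lemma:factor} both to $Y$ and to $Y^\perp$. So one of $M,M'$ is $\ls H'$, and one of them is $\ls H$. As $H\cap H'=\{1\}$, no infinite group satisfies both relations. We may thus assume that $M\ls H$ and $M'\ls H'$.

For the reverse relations, let $E$ be an $(HH',MM')$-sheet, $E_1$ an $(M,H)$-sheet and $E_2$ an $(M',H')$-sheet. An $H$-orbit and an $H'$-orbit share at most one point, so $E_1\cap E_2$ meets the $A_1$-orbits in sets of bounded size. Hence $\mu(E_1\cap E_2)<\infty$, and $E_1\cap E_2$ meets almost every $A_2$-orbit in a finite set. Since $E_2$ is $M'$-invariant, the function
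\[
n(\tau)=|\{x\in M'\mid x\tau\in E_1\}|
\]
is finite almost everywhere on $E_2$. It is invariant under $H\times MM'$.

The set $\{\tau\in E\cap E_1\mid n(\tau)\le k\}$ is therefore $(H\times M)$-invariant, and meets each $MM'$-orbit in at most $k$ orbits of $M$. Being contained in $E$, it is an $(H,M)$-sheet. These sheets cover $E\cap E_1\cap E_2$ as $k$ varies, so $H\ls M$. The same argument gives $H'\ls M'$.
\end{proof}

\subsection{Supports of free pairs}

\begin{prop}\label{prop:free-pairs}
For every free pair $Y\subseteq S_1$, the support $Q_Y=\varphi_\sigma(A_Y)$ is wide, and we have $A_Y\es Q_Y$ and $A_{Y^\perp}\es C(Q_Y)$.
\end{prop}

\begin{proof}
The group $Q_Y$ is a nontrivial parabolic subgroup, so it is infinite. By \eqref{eq:normalizer} and Lemma~\ref{lemma:normalizer}(1),
\begin{equation}\label{eq:envelope}
A_Y\times A_{Y^\perp}\ls Q_Y\cdot C(Q_Y).
\end{equation}
We call $Y$ \emph{good} at $\sigma$ if $C(Q_Y)$ is infinite, and \emph{bad} otherwise.

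\medskip\noindent
\emph{Step 1: the conclusion holds if $Y$ is good.} We apply Proposition~\ref{prop:matching} to \eqref{eq:envelope}. The relation $A_{Y^\perp}\es Q_Y$ would give $A_Y\ls Q_Y\ls A_{Y^\perp}$, contradicting Lemma~\ref{lemma:calculus}(3). Hence $A_Y\es Q_Y$ and $A_{Y^\perp}\es C(Q_Y)$. In particular $Q_Y$ is measure equivalent to the free group $F_2$.

An Artin group with connected defining graph is generated by a family of infinite order elements with connected commutation graph: take the vertices, and a nontrivial central element in the subgroup of each edge. Such a group has fixed price $1$, so it is not measure equivalent to $F_2$ \cite{Gab}. The defining graph of $Q_Y$ is therefore disconnected, and $Q_Y$ is wide.

\medskip\noindent
\emph{Step 2: if one free pair is bad, then all are bad and have the same support.} Let $Y$ be bad, and let $Y'\subseteq Y^\perp$ be a free pair. Since $C(Q_Y)$ is finite, \eqref{eq:envelope} gives $A_{Y^\perp}\ls Q_Y$. Hence $Q_{Y'}\subseteq Q_Y$.

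Suppose that $Y'$ is good. By Step~1 and Lemma~\ref{lemma:normalizer}(2), the group $C(Q_{Y'})$ is parabolic, and $A_Y\subseteq A_{Y'^\perp}\ls C(Q_{Y'})$. Then $Q_{Y'}\subseteq Q_Y\subseteq C(Q_{Y'})$, which is absurd because a wide subgroup is not abelian. So $Y'$ is bad, and by symmetry $Q_{Y'}=Q_Y$. Lemma~\ref{lemma:extension}(1) extends this to all free pairs.

\medskip\noindent
\emph{Step 3: the set $\Sigma_0$ where the free pairs are bad is null.} Let $Q(\sigma)$ be their common support, for $\sigma\in\Sigma_0$. The set $\Sigma_0$ and the field $Q$ can be defined using any one free pair $Y$, so they are invariant under every $A_Y$. These subgroups generate $A_1$, whence $A_1\ls N(Q(\sigma))$. As $Q(\sigma)$ has finite index in its normalizer, we get $A_2\ls A_1\ls Q(\sigma)$. So $Q(\sigma)$ has finite index in $A_2$, and equals $A_2$.

Fix a free pair $Y$. Since $Y^\perp$ contains a free pair, both $A_Y$ and $A_{Y^\perp}$ have support $A_2$ on $\Sigma_0$. Neither is elliptic in the tree of a free pair of $\Gamma_2$. By Lemmas~\ref{lemma:commuting} and~\ref{lemma:ends}, for $\sigma\in\Sigma_0$ there is a nontrivial proper parabolic subgroup $P$ with $A_Y\times A_{Y^\perp}\ls N(P)$. Hence $A_Y\times A_{Y^\perp}\ls P\cdot C(P)$. If $C(P)$ is finite, then $A_Y\ls P$. If it is infinite, Proposition~\ref{prop:matching} gives $A_Y\ls P$ or $A_{Y^\perp}\ls P$. In all cases one of the two supports is proper, a contradiction.
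\end{proof}

\subsection{The poset of small parabolic subgroups}

Let $\calp_i$ be the set of parabolic subgroups of $A_i$ of rank at most $6$, ordered by inclusion. An isomorphism $\calp_1\to\calp_2$ of posets preserves the rank. We call it \emph{admissible} if a rank $2$ subgroup is free exactly when its image is.

\begin{theo}\label{theo:poset}
For almost every $\sigma$, the map $\varphi_\sigma$ restricts to an admissible isomorphism $\calp_1\to\calp_2$.
\end{theo}

\begin{proof}
Say that parabolic subgroups $P\le A_1$ and $Q\le A_2$ are \emph{matched} if $P\es Q$. In that case $\varphi_\sigma(P)\subseteq Q$ and $Q\ls P\ls\varphi_\sigma(P)$. So $\varphi_\sigma(P)$ has finite index in $Q$, and equals $Q$. Likewise $\psi_\sigma(Q)=P$. Thus $\varphi_\sigma$ and $\psi_\sigma$ are inverse order isomorphisms between the sets of matched subgroups. These sets are closed under finite intersections, by Lemma~\ref{lemma:calculus}(2).

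Proposition~\ref{prop:free-pairs}, applied at the points $g^{-1}\sigma$ with $g\in A_1$, shows that $gA_{Y^\perp}g^{-1}$ is matched for every free pair $Y$. By Lemma~\ref{lemma:extension}(2), every parabolic subgroup of $A_1$ of rank at most $7$ is matched. The same holds in $A_2$.

A parabolic subgroup $P$ of rank $r\le 7$ is the top of a chain of length $r$ of matched subgroups, so $\varphi_\sigma(P)$ has rank at least $r$. Suppose that $r\le 6$ and that this rank exceeds $r$. Then $\varphi_\sigma(P)$ contains a parabolic subgroup of rank $r+1$. Its image under $\psi_\sigma$ has rank at least $r+1$ and lies in $P$, which is impossible. By symmetry, $\varphi_\sigma$ restricts to an isomorphism $\calp_1\to\calp_2$. A wide subgroup of rank $2$ is free, so Proposition~\ref{prop:free-pairs} and its mirror version give admissibility.
\end{proof}

\section{Combinatorial rigidity}\label{sec:combinatorial}

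\emph{We recover the elements of the group from the poset of small parabolic subgroups, and deduce that admissible isomorphisms are algebraic.}

\subsection{Frames}

We refer to parabolic subgroups of rank $1$ as \emph{twists}. Two distinct twists intersect trivially, and lie in at most one parabolic subgroup of rank $2$. A parabolic subgroup of rank $2$ is abelian if and only if it contains exactly two twists, so this property is visible in the poset. The \emph{frame} at an element $g$ is the set of twists
\[
\calf(g)=\{g\gen sg^{-1}\mid s\in S\}.
\]

\begin{lemma}\label{lemma:frame}
Let $Y=\{s,t\}$ be a free pair. The frame $\calf(g)$ contains $\gen s$ and $\gen t$ if and only if $g\in A_{Y^\perp}$.
\end{lemma}

\begin{proof}
Suppose that $g\gen{s'}g^{-1}=\gen s$ and $g\gen{t'}g^{-1}=\gen t$. By Lemma~\ref{lemma:normalizer}(2), we have $\{s',t'\}=Y$ and $g=g_0z$ with $g_0\in A_Y$ and $z\in A_{Y^\perp}$. In the free group $A_Y$, the subgroups $\gen s$ and $\gen t$ are self-normalizing and not conjugate. So $g_0\in\gen s\cap\gen t=\{1\}$. The converse is clear.
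\end{proof}

Since every vertex lies in a free pair, distinct elements have distinct frames.

\begin{prop}\label{prop:frames}
Every admissible isomorphism $\theta:\calp_1\to\calp_2$ sends frames to frames.
\end{prop}

\begin{proof}
Composing $\theta$ with inner automorphisms on either side preserves admissibility. So it suffices to treat $\calf(1)$.

\medskip\noindent
\emph{Step 1: three generators $a,b,c$ with all labels $\infty$.} All rank $2$ parabolic subgroups of $\theta(A_{\{a,b,c\}})$ are free. Write this group as $hA_Zh^{-1}$. Then $|Z|=3$ and $A_Z$ is free on $Z$. We claim that $\theta\gen a$, $\theta\gen b$ and $\theta\gen c$ lie in $\calf(g)$ for some $g\in hA_Z$.

We may assume that $h=1$. In the Cayley tree of $A_Z$, each nontrivial parabolic subgroup $gA_{Z'}g^{-1}$ has a minimal invariant subtree, with vertex set $gA_{Z'}$. The subgroups $\theta(A_{\{a,b\}})$, $\theta(A_{\{b,c\}})$ and $\theta(A_{\{a,c\}})$ pairwise share a twist, so their subtrees intersect pairwise. The three subtrees therefore have a common vertex $g$. The three subgroups are then the $gA_{Z'}g^{-1}$ with $Z'\subseteq Z$ and $|Z'|=2$, and their pairwise intersections belong to $\calf(g)$.

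\medskip\noindent
\emph{Step 2: a nonempty set $X$ of at most four generators.} We show that the twists $\theta\gen c$, for $c\in X$, lie in a common frame. Choose $a$ with label $\infty$ to all of $X$, and $b$ with label $\infty$ to all of $X\cup\{a\}$. Let $X'=X\cup\{a,b\}$. We may assume that $\theta(A_{X'})=A_U$ for some $U\subseteq S_2$. By Step~1 and Theorem~\ref{theo:parabolic}(3), for each $c\in X$ there is $g_c\in A_U$ whose frame contains $\theta\gen a$, $\theta\gen b$ and $\theta\gen c$.

Fix $c$, and write $\theta\gen a=g_c\gen{a'}g_c^{-1}$ and $\theta\gen b=g_c\gen{b'}g_c^{-1}$. Then $\{a',b'\}$ is a free pair. By Lemma~\ref{lemma:frame}, for every $c'\in X$ we have $g_c^{-1}g_{c'}\in A_{U\cap\{a',b'\}^\perp}$. Suppose that $U\cap\{a',b'\}^\perp$ contains a vertex $z$. Then $g_c\gen zg_c^{-1}$ spans an abelian parabolic subgroup with each of $\theta\gen a$ and $\theta\gen b$. Its preimage is a twist of $A_{X'}$ that commutes with $a$ and $b$. This is impossible, since $A_{X'}\cap A_{\{a,b\}^\perp}=\{1\}$. So all the $g_c$ are equal.

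\medskip\noindent
\emph{Step 3: all generators.} For a free pair $Y=\{s,t\}\subseteq S_1$, let $L_Y$ be the set of $g\in A_2$ whose frame contains $\theta\gen s$ and $\theta\gen t$. By Step~2, these sets are nonempty and intersect pairwise. By Lemma~\ref{lemma:frame}, they are standard cosets. Theorem~\ref{theo:parabolic}(5) provides a common element $g$, and then $\theta(\calf(1))\subseteq\calf(g)$. Thus $|S_1|\le|S_2|$. The same argument for $\theta^{-1}$ gives $|S_1|=|S_2|$, so $\theta(\calf(1))=\calf(g)$.
\end{proof}

\subsection{The rigidity statement}

\begin{theo}[Crisp \cite{Cri}]\label{theo:crisp}
Let $\gen{s,t}$ and $\gen{s',t'}$ be Artin groups defined by single edges with labels $m,m'\ge 3$. Let $\Phi$ be a bijection between them with $\Phi(1)=1$, which sends left cosets of $\gen s$ onto left cosets of $\gen{s'}$, and left cosets of $\gen t$ onto left cosets of $\gen{t'}$. Then $m=m'$, and there is a sign $\varepsilon$ such that $\Phi$ is the isomorphism given by $s\mapsto (s')^\varepsilon$ and $t\mapsto (t')^\varepsilon$.
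\end{theo}

Indeed, such a bijection is an isomorphism between the coset graphs, which are the links of rank $2$ vertices in the Deligne complex. The coset graph has girth $2m$ (\cite{AS}, \cite[Lemma~39]{Cri}). Its only nontrivial automorphism fixing the base edge pointwise is induced by inverting both generators \cite[Proposition~40]{Cri}.

\begin{theo}\label{theo:combinatorial}
Let $\theta:\calp_1\to\calp_2$ be an admissible isomorphism. Then $\Gamma_1$ and $\Gamma_2$ are isomorphic as labeled graphs. If they are braid-connected, then there is a unique standard isomorphism $A_1\to A_2$ that agrees with $\theta$ on twists.
\end{theo}

\begin{proof}
Proposition~\ref{prop:frames} gives a bijection $\Phi:A_1\to A_2$ and bijections $\pi_g:S_1\to S_2$ such that
\begin{equation}\label{eq:frames}
\theta(g\gen sg^{-1})=\Phi(g)\gen{\pi_g(s)}\Phi(g)^{-1}\qquad(g\in A_1,\ s\in S_1).
\end{equation}
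Each $\pi_g$ and its inverse preserve the labels $2$ and $\infty$.

Let $s\in S_1$ and $g'\in g\gen s$. For every free pair $Y\subseteq s^\perp$, the frames at $g$ and $g'$ share the two twists indexed by $Y$. Lemma~\ref{lemma:frame} gives $\Phi(g)^{-1}\Phi(g')\in A_{\pi_g(Y^\perp)}$. Intersecting over all such $Y$ and using Lemma~\ref{lemma:extension}(2), we obtain
\[
\Phi(g')\in\Phi(g)\gen{\pi_g(s)}.
\]
By \eqref{eq:frames}, the permutation $\pi_g^{-1}\pi_{g'}$ then fixes $s^\perp\cup\{s\}$ pointwise. If $u,v$ are distinct vertices outside this set, the extension property gives $w\in s^\perp$ with $m_{uw}=2$ and $m_{vw}=\infty$. So the permutation cannot send $u$ to $v$, and $\pi_{g'}=\pi_g$.

It follows that $\pi_g=\pi$ is independent of $g$. Arguing in the same way with $\theta^{-1}$, we see that $\Phi$ maps every coset $g\gen s$ onto $\Phi(g)\gen{\pi(s)}$.

Let $st$ be an edge with label at least $3$, and let $g\in A_1$. Theorem~\ref{theo:crisp} applies to the bijection $x\mapsto\Phi(g)^{-1}\Phi(gx)$ from $A_{\{s,t\}}$ to $A_{\{\pi(s),\pi(t)\}}$. Hence $\pi$ preserves all labels, which proves the first assertion. Moreover, there is a sign $\varepsilon(g,s)=\varepsilon(g,t)$ such that
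\[
\Phi(gs^k)=\Phi(g)\pi(s)^{\varepsilon(g,s)k}\qquad(k\in\ZZ),
\]
and similarly for $t$.

Assume now that $\Gamma_1$ is braid-connected. Then $\varepsilon(g,s)$ is defined for every $s$, and does not depend on $s$. By the last formula it is constant along each coset $g\gen s$, so it is a constant $\varepsilon$. Let $\beta$ be the isomorphism given by $s\mapsto\pi(s)^\varepsilon$. Then $\Phi(g)=\Phi(1)\beta(g)$ for all $g$. By \eqref{eq:frames}, the standard isomorphism $\ad(\Phi(1))\circ\beta$ agrees with $\theta$ on twists.

For uniqueness, suppose that a standard automorphism $s\mapsto g\pi(s)^\varepsilon g^{-1}$ preserves every twist. Then $\calf(g)=\calf(1)$, so $g=1$ and $\pi$ is the identity. Finally $\varepsilon=1$, because $\gen{sts^{-1}}\neq\gen{s^{-1}ts}$ for a free pair $\{s,t\}$.
\end{proof}

\section{Measure equivalence rigidity and applications}\label{sec:theorems}

\emph{We combine the last two sections to prove the results announced in the introduction.}

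\subsection{Classification and superrigidity}

\begin{proof}[Proof of Theorem~\ref{theo:coupling}]
Isomorphic labeled graphs define isomorphic groups. Conversely, let $\Sigma$ be a coupling. By Theorems~\ref{theo:poset} and~\ref{theo:combinatorial}, the labeled graphs are isomorphic. In the braid-connected case, let $\alpha_\sigma$ be the unique standard isomorphism that agrees with $\varphi_\sigma$ on twists. It depends measurably on $\sigma$, as there are only countably many twists and standard isomorphisms. Equivariance follows from \eqref{eq:equivariance} and uniqueness.
\end{proof}

\begin{lemma}\label{lemma:icc}
If $\Gamma$ has the extension property, then $\hA_\Gamma$ is isomorphic to the group of standard automorphisms of $A_\Gamma$, and its nontrivial conjugacy classes are infinite.
\end{lemma}

\begin{proof}
The last paragraph of the proof of Theorem~\ref{theo:combinatorial} shows that $\hA_\Gamma$ acts faithfully on the set of twists. This gives the first assertion. An element with finite conjugacy class centralizes a finite-index subgroup of $A_\Gamma$, hence a nontrivial element of each twist. It therefore preserves each twist, and is trivial.
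\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rigid}]
By Theorem~\ref{theo:coupling} and Lemma~\ref{lemma:icc}, we are in the following situation.
\begin{itemize}
\item[$(\dagger)$] The group $A_\Gamma$ has finite index in the countable group $\hA_\Gamma$, whose nontrivial conjugacy classes are infinite. Every self-coupling of $A_\Gamma$ has a measurable map to $\hA_\Gamma$ that is equivariant for the action of $A_\Gamma\times A_\Gamma$ by left and right multiplication.
\end{itemize}
Under $(\dagger)$, every countable group measure equivalent to $A_\Gamma$ maps to $\hA_\Gamma$ with finite kernel and finite-index image. This is \cite[Theorem~2.6]{BFS}, in the form given in \cite[Theorem~5.3]{HH1}.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
(1) There are at most $9(2n)^8$ pairs $(X,\ell)$ in the definition of the extension property. For each of them, the vertices outside $X$ are suitable independently, each with probability at least $n^{-8/9}$. So the extension property fails with probability at most
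\[
9(2n)^8\big(1-n^{-8/9}\big)^{n-8},
\]
which tends to $0$. Similarly, with probability tending to $1$, any two vertices are joined by a path of two edges with labels at least $3$. Theorem~\ref{theo:rigid} applies.

(2) Add $n$ vertices to the given graph, and label the new pairs independently and uniformly in $\{2,3,\infty\}$. The same estimates, using the new vertices as witnesses, show that the result satisfies the hypotheses of Theorem~\ref{theo:rigid} with probability tending to $1$.

(3) On the vertex set $\{1,\dots,n\}$, put $m_{ij}=4$ if $|i-j|=1$ and $m_{ij}=\infty$ if $|i-j|=2$. Choose the other labels independently and uniformly in $\{2,\infty\}$. This graph is braid-connected. In a complete subgraph, the edges labeled $4$ are disjoint and the other labels are $2$, so the associated Coxeter group is finite. Thus the Artin group is of type FC.

Given $X$ with $|X|\le 8$, at least $n-40$ vertices have only random labels to $X$. So the extension property holds with probability tending to $1$. For any fixed $d$, with probability tending to $1$ there are also $d$ pairwise commuting generators, and the dimension is at least $d$. All finite labels here are even, so the case of Theorem~\ref{theo:parabolic}(2) that these examples require is covered by \cite{AF}.
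\end{proof}

\subsection{Actions, lattice embeddings and commensurations}

\begin{proof}[Proof of Theorem~\ref{theo:applications}]
(1) By \cite[Lemma~4.18]{Fur2}, property $(\dagger)$ implies that a free ergodic action stably orbit equivalent to $A\curvearrowright\Omega$ is virtually conjugate to it.

Consider the splitting of $A$ along a free pair $Z$. The edge group $A_{S\setminus Z}$ has infinite index in both vertex groups. Since $S$ is irreducible, Lemma~\ref{lemma:core} shows that the intersection of all its conjugates is trivial. By the chain condition, finitely many conjugates already intersect trivially. Under these hypotheses, Ioana's theorem \cite[Theorem~1.1]{Ioa} states that $L^\infty(\Omega)$ is the only Cartan subalgebra of $L^\infty(\Omega)\rtimes A$ up to unitary conjugacy. An isomorphism of the crossed products thus yields an orbit equivalence \cite{Sin}, and we are in the previous case.

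(2) The group $\mathsf G$ with its Haar measure is a self-coupling of $A$. The conclusion follows from $(\dagger)$ by the argument of Furman and Kida given in \cite[Section~10.3]{HH1}, which uses no other property of $A$.

(3) Let $f:G_1\to G_2$ be an isomorphism between finite-index subgroups of $A$. The quotient of $A\times A$ by the graph of $f$, with counting measure, is a self-coupling of $A$. Its base point $\sigma$ is fixed by $(g,f(g))$ for all $g\in G_1$. Theorem~\ref{theo:coupling} gives $\ad(f(g))=\ad(\alpha_\sigma(g))$, and $A$ has trivial center by Lemma~\ref{lemma:icc}. So $f$ is the restriction of $\alpha_\sigma$. Uniqueness and the description of $\Out(A)$ follow from Lemma~\ref{lemma:icc}.
\end{proof}

\end{document}
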